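\documentclass[reqno]{amsart}
\usepackage[margin=1.2in]{geometry}
\usepackage{amsmath,amssymb,amsthm,hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\ve}{\varepsilon}
\newcommand{\np}{\nabla^\perp}
\newcommand{\jt}{\langle t\rangle}
\newcommand{\cH}{\mathcal H}
\newcommand{\cR}{\mathcal R}
\newcommand{\fM}{\mathfrak M}
\newcommand{\bu}{\mathbf u}
\newcommand{\bn}{\mathbf n}
\newcommand{\be}{\mathbf e}
\newcommand{\sS}{\mathsf S}
\newcommand{\sT}{\mathsf T}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\begin{document}

\title{Multi-soliton solutions of the 2D Euler equations}
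\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct solutions of the incompressible Euler equations in $\R^2$ that converge, as $t\to\infty$, to a prescribed finite sum of travelling waves with distinct velocities. The waves are assumed nondegenerate, with H\"older continuous vorticity carried by closed streamlines around elliptic points. They need not be symmetric, concentrated or stable. The solution is as regular as the waves, the rate of convergence is optimal, and for Arnold-stable waves the solution is unique. For $\ve$-concentrated vortices of general radial profile we obtain estimates uniform in $\ve$ along every point vortex motion that separates into pairs with distinct velocities, starting from any finite time. In particular we follow two pairs through a head-on collision, and we show that the incoming and outgoing solutions match up to $e^{-c/\ve^2}$.
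\end{abstract}

\maketitle

\section{Introduction}

The vorticity of an ideal incompressible fluid in the plane obeys
\begin{equation}\label{euler}
\partial_t\omega+u\cdot\nabla\omega=0,\qquad u=\np G\omega=K*\omega,
\end{equation}
where $G\omega=-\frac1{2\pi}\log|\cdot|*\omega$, $x^\perp=(x_2,-x_1)$ and $K(x)=-x^\perp/(2\pi|x|^2)$. Bounded, compactly supported data generate a unique global solution, and H\"older regularity is propagated; see \cite{MB}. We look for \emph{multi-solitons}, that is, solutions that converge to a sum of travelling waves as $t\to\infty$.

Small vortices of circulations $m_i$ move approximately according to the Kirchhoff--Routh system
\begin{equation}\label{KR}
\dot\xi_i=\sum_{l\ne i}m_lK(\xi_i-\xi_l).
\end{equation}
On bounded time intervals this was justified in \cite{MP}, and with a description of the cores in \cite{DDMW}. Two opposite point vortices translate rigidly, and this motion is desingularized by travelling vortex pairs with cores of size $\ve$ \cite{SV,DDMPpair}.

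D\'avila, del Pino, Musso and Parmeshwar \cite{DDMP} constructed a solution, odd in both variables, that converges to two such pairs moving in opposite directions. Their cores have the profile $\Gamma_+^\gamma$, where $\Gamma$ is radial and $-\Delta\Gamma=\Gamma_+^\gamma$. They assume that $\gamma>18$, that $\ve$ is small, and that $t\ge T_0$ with $T_0$ large. In units of the core vorticity, their remainder is $O((\ve/t)^{1-\sigma})$ and has a doubly logarithmic modulus of continuity. We shall treat any number of waves from the following class. Fix an integer $k\ge1$ and $\alpha\in(0,1)$, put $\beta=\alpha/2$, and write $a\wedge b=a_1b_2-a_2b_1$.

\begin{definition}\label{def}
Let $U\in C_c(\R^2)$, $c\in\R^2$ and $\Psi=GU-c\wedge x$. We call $U$ a \emph{regular wave} with velocity $c$ if its support lies in the interior of finitely many disjoint closed topological discs $D_i$, the \emph{cores}, such that:
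\begin{itemize}
\item $\Psi$ is constant on $\partial D_i$, and $U=f_i(\Psi)$ in $D_i$ with $f_i\in C^{k-1,\alpha}(\R)$;
\item $\Psi$ has exactly one critical point in $D_i$, and this point is nondegenerate.
\end{itemize}
\end{definition}

Then $U(x-ct)$ solves \eqref{euler}. The circulation $m_i=\int_{D_i}U=-\int_{\partial D_i}\partial_n\Psi$ is not zero. The total circulation $\int U$ vanishes if $c\ne0$, because $c\int U=\int U\,K*U=0$. For a regular wave with $\int U=0$ we use two further notions.

A vector field $\eta\in C^{1,\beta}$ on the cores, with zero flux through every level curve of $\Psi$, is a \emph{steady deformation} if for some $b\in\R^2$ the function
\begin{equation}\label{steady}
-G(\eta\cdot\nabla U)+\eta\cdot\nabla\Psi-b\wedge x
\end{equation}
is constant on each of these curves. The wave is \emph{nondegenerate} if every steady deformation with $\int x\,(\eta\cdot\nabla U)=0$ has $b=0$ and $\eta\cdot\nabla\Psi=a\cdot\nabla\Psi$ for a single vector $a$. In words, the only nearby travelling waves with the same rearrangement class and impulse are, to first order, the translates of $U$.

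The wave is \emph{stable}, in the sense of Arnold \cite{Ar}, if the $f_i$ are $C^1$ and nondecreasing and
\begin{equation}\label{stable}
\int\phi\,G\phi<\sum_i\int_{D_i}\frac{\phi^2}{f_i'(\Psi)}
\end{equation}
for all $\phi\in L^2(\bigcup D_i)\setminus\{0\}$ such that $\int x\phi=\int_{D_1}x\phi=0$ and $\int_{D_i}\phi\,h(U)=0$ for every $i$ and every $h\in C^1(\R)$. Here $0/0=0$. Stable waves are nondegenerate (Lemma \ref{stabnd}).

\begin{theorem}\label{main}
Let $U_1,\dots,U_N$ be nondegenerate regular waves with zero total circulation and pairwise distinct velocities $c_j$. Let $D_i$, $i\in I_j$, be the cores of $U_j$, and let $a_j\in\R^2$. There are $T_0,C>0$ and a solution of \eqref{euler} on $[T_0,\infty)$ of the form
\begin{equation}\label{form}
\omega(x,t)=\sum_{j=1}^N\sum_{i\in I_j}\big[1_{D_i}f_i(\Theta_i)\big]\big(x-A_j(t),t\big),
\end{equation}
where
\begin{equation}\label{mainest}
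|A_j(t)-a_j-c_jt|\le\frac Ct,\qquad |\dot A_j(t)-c_j|+\|\Theta_i(t)-\Psi_j\|_{C^k(D_i)}\le\frac C{t^2}.
\end{equation}
In particular $\omega$ is bounded in $C^{k-1,\alpha}(\R^2)$, uniformly in time.

If all the waves are stable, then $\omega$ is the only bounded solution that is supported in $\bigcup_j\bigcup_{i\in I_j}(D_i+a_j+c_jt)$ for large $t$ and satisfies $\|\omega(t)-\sum_jU_j(\cdot-a_j-c_jt)\|_{L^1}\to0$.
\end{theorem}

Our second result concerns concentrated vortices. A \emph{radial vortex} is a radial regular wave $W$ with $c=0$ and one circular core. Every compactly supported, H\"older continuous, radial $W\ge0$ with $W(0)>0$ is an example, with $k=1$ and a suitable $\alpha$. The profile $\Gamma_+^\gamma$ is an example for every $\gamma>0$, whenever $k-1+\alpha\le\gamma$.

\begin{theorem}\label{conc}
Let $W_i=f_i(\Gamma_i)$, with $\Gamma_i=GW_i$ and $1\le i\le 2N$, be radial vortices with cores $D_i$ and circulations $m_{2j-1}=-m_{2j}$. Put $I_j=\{2j-1,2j\}$. Let $\xi^*$ be any collision-free solution of \eqref{KR} on $[t_0,\infty)$ such that
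\[
\xi^*_i(t)-c_j^*t\to a_i\quad\text{as }t\to\infty,\qquad i\in I_j,
\]
with $a_{2j-1}\ne a_{2j}$ and pairwise distinct $c^*_j$. For all small $\ve>0$ there are travelling waves
\[
U_j^\ve(x)=\frac1{\ve^2}\sum_{i\in I_j}\big[1_{D_i}f_i(\Theta^\infty_i)\big]\Big(\frac{x-a_i}\ve\Big)\quad\text{with velocities }c_j=c_j^*+O(\ve^4),
\]
and a solution of \eqref{euler} on the whole interval $[t_0,\infty)$,
\[
\omega_\ve(x,t)=\frac1{\ve^2}\sum_{i=1}^{2N}\big[1_{D_i}f_i(\Theta_i)\big]\Big(\frac{x-Z_i(t)}\ve,t\Big),
\]
such that, with $\jt=2+t-t_0$ and $C$ independent of $\ve$ and $t$,
\begin{gather}
\|\Theta_i-\Gamma_i\|_{C^k(D_i)}+\jt^2\|\Theta_i-\Theta_i^\infty\|_{C^{k-1}(D_i)}\le C\ve^2,\label{concest}\\
\jt\,|Z_i-\xi_i^*-(c_j-c_j^*)t|+\jt^2\,|Z_{2j-1}-Z_{2j}-\xi^*_{2j-1}+\xi^*_{2j}|\le C\ve^4,\qquad i\in I_j.\label{Zest}
\end{gather}
If the $f_i$ are $C^1$ and nondecreasing, then the $U_j^\ve$ are stable and $\omega_\ve$ is unique in the sense of Theorem \ref{main}.
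\end{theorem}

The motion considered in \cite{DDMP} consists of four vortices of alternating sign at $(\pm p_*(t),\pm q_*(t))$. It exists for all real $t$ and describes two pairs that collide and exchange partners. Normalise time so that $p_*(0)=q_*(0)$. If $\omega$ converges to two pairs as $t\to+\infty$, then $\omega(x_2,x_1,-t)$ is a solution that converges to two pairs as $t\to-\infty$. Remark 1.3 of \cite{DDMP} asks whether these solutions can be continued compatibly through the collision. We prove that they can, up to an exponentially small error.

\begin{corollary}\label{match}
Take this motion, with profiles $\pm W$ for a radial vortex $W$. Let $T>0$ and $t_0=-T-3$. There is $c>0$ such that, for small $\ve$, the solution in Theorem \ref{conc} can be chosen to satisfy
\[
|\omega_\ve(x_1,x_2,t_\ve+t)-\omega_\ve(x_2,x_1,t_\ve-t)|\le e^{-c/\ve^2},\qquad x\in\R^2,\quad |t|\le T,
\]
for some $t_\ve=O(\ve^4)$.
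\end{corollary}

\begin{remark}
For $W=\Gamma_+^\gamma$ with $\gamma\ge1$, estimate \eqref{concest} gives a remainder $O(\ve^2/t^2)$ in the uniform norm, in place of $O((\ve/t)^{1-\sigma})$. The same bound holds for $k-2$ derivatives in the core variable when $k\ge2$.

Our pairs $U_j^\ve$ are normalised by their distribution function, and those of \cite{DDMPpair,DDMP} by their nonlinearity. The latter are also stable (Proposition \ref{pairs}), so Theorem \ref{main} applies to them. It shows that the solution of \cite{DDMP} is unique and has the regularity stated above.
\end{remark}

\begin{remark}
The rate $t^{-2}$ for $\Theta_i$ is optimal. In the symmetric motion, $q_*(t)-q_*(\infty)$ is of exact order $t^{-2}$. The points $Z_i$ in our proof are the centres of mass of the cores up to an exponentially small error. By \eqref{Zest}, the impulse of each pair, which is invariant under translations, converges at exactly this rate.
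\end{remark}

\begin{remark}
Nondegeneracy is a hypothesis of Theorem \ref{main}. We verify it for the concentrated waves that come from any nondegenerate translating configuration of point vortices. These include all pairs, and the translating equilateral triangles, which are unstable solutions of \eqref{KR} \cite{Aref}. Definition \ref{def} excludes vortex patches. It also excludes the Lamb dipole, whose support contains hyperbolic stagnation points. We do not decide whether the error in Corollary \ref{match} vanishes, and we do not control $\omega_\ve$ as $t\to-\infty$.
\end{remark}

Several related results have appeared since \cite{DDMP}. Choi, Jeong and Yao \cite{CJY} proved $L^1$ orbital stability of concentrated odd-odd quadrupoles for all $t\in\R$. Abe, Jeong and Yao \cite{AJY} proved forward stability of ordered Lamb dipoles in a half-plane, and Min \cite{Min} studied two approaching Lamb dipoles. These works treat open sets of symmetric data and do not give convergence to a sum of waves. Expanding triples of vortices were constructed in \cite{Zb,DDMPexp}.

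Solving backwards from a sequence of terminal times, as in \cite{DDMP}, is the method of Merle and Martel \cite{Me,Ma}. The topological treatment of unstable modes comes from \cite{CMM}. In \cite{CL}, instability is overcome by interactions that decay at a large exponential rate. Our interactions decay only algebraically. In such problems one usually builds approximate solutions of high polynomial order \cite{KMR,DG}. We obtain exponentially accurate ones by iterating on shrinking complex domains, a device from the theory of slow--fast systems \cite{Ne,Mk}. The analyticity of the Biot--Savart law in Lagrangian variables goes back to \cite{Se}.

\section{Scheme of the proof}\label{scheme}

We describe each core by its family of level curves. Particles travel around these curves much faster than the waves deform one another. The shape of a wave is therefore determined by an elliptic equation in which the time derivative is a perturbation. Solving this equation iteratively gives an approximate solution with error $O(e^{-\delta t})$ for some small $\delta>0$. This is done in Sections \ref{traj} and \ref{approx}.

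Inside a core the flow stretches at most linearly. The linearised equation therefore has only finitely many modes that grow faster than $e^{\mu|t|}$, however small $\mu>0$ is. Taking $\mu<\delta$, we solve backwards from $t=T$ and remove these modes by a degree argument in Section \ref{full}. Section \ref{proofs} contains the limit $T\to\infty$ and the proof of uniqueness.

\subsection{Vortex cores}
The boundary of a core is a regular level curve, so we may fix slightly larger cores $D_i=D_i^0\Subset D_i^1\Subset\dots\Subset D_i^4$. We take $f_i=0$ for the new values of $\Psi$. Enlargement preserves nondegeneracy. Indeed, if $b=0$ and $\eta\cdot\nabla U=0$, then \eqref{steady} and the flux condition give $\eta\cdot\nabla\Psi=0$.

Let $B$ be the closed unit disc, with points $y$ and polar coordinates $(r,\theta)$. There is an orientation preserving $C^{k,\alpha}$ diffeomorphism $\Phi_i^0=\xi_i^0+\phi_i^0:B\to D_i^4$, with $\phi_i^0(0)=0$, such that
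\begin{equation}\label{chart}
\nabla(\Psi\circ\Phi_i^0)=\Omega_i(y)\,y,\qquad\Omega_i\in C^{k-1,\alpha}(B)\text{ radial and nowhere zero};
\end{equation}
see Appendix \ref{appA}. For a radial vortex we take a dilation. Set $V_i=U\circ\Phi_i^0$, which is radial, and $\bn_i=\nabla\Psi\circ\Phi_i^0$. We use the Banach spaces
\begin{gather*}
E=\{\phi\in C^{k,\beta}(B;\R^2):\phi(0)=0\},\qquad \fM=\{y_1b_1+y_2b_2:\ b_1,b_2\in C^{k-1,\beta}(B)\},\\
F=\{g\in C^1(B):\ g(0)=0,\ \partial_1g,\partial_2g\in\fM\},
\end{gather*}
where $\fM$ has the quotient norm. The space $\fM$ is a module over $C^{k-1,\beta}$ and contains the $C^{k,\beta}$ functions that vanish at $0$. Let $R_\vartheta$ be the rotation by $\vartheta$, and put
\[
\Pi g=\frac1{2\pi}\int_0^{2\pi}g\circ R_\vartheta\,d\vartheta,\qquad
\partial_\theta^{-1}g=\frac1{2\pi}\int_0^{2\pi}(\vartheta-\pi)\,g\circ R_\vartheta\,d\vartheta,\qquad F_0=F\cap\ker\Pi .
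\]
Then $\partial_\theta\partial_\theta^{-1}=1-\Pi$. The area enclosed by $\phi(\{|y|=r\})$ is $\pi\Pi(\phi\wedge\partial_\theta\phi)$.

\begin{lemma}\label{calc}
Fix a core and drop its index.
\begin{enumerate}
\item[(a)] The maps $(a,b)\mapsto\Pi(a\,\partial_\theta b)$ and $(a,b)\mapsto\partial_\theta^{-1}(a\,\partial_\theta b)$ are bounded from $\{a,b\in C^{k,\beta}(B):a(0)=0\}$ to $F$.
\item[(b)] The map $\eta\mapsto\bn\cdot\eta$ is bounded from $E$ to $F$ and has a bounded linear right inverse $\mathcal D$.
\item[(c)] For small $g\in F_0$ there is a unique small radial $\varrho\in F$ such that $\phi[g]=\phi^0+\mathcal D(g+\varrho)$ satisfies $\Pi(\phi[g]\wedge\partial_\theta\phi[g])=\Pi(\phi^0\wedge\partial_\theta\phi^0)$. The map $g\mapsto\phi[g]\in E$ is analytic.
\item[(d)] The map $V\mapsto\big(K*(V\circ\phi^{-1})\big)\circ\phi$ is bounded from the $C^{k-1,\beta}(\R^2)$ functions supported in $B$ to $C^{k,\beta}(B)$. It depends analytically on $\phi\in E$ near $\phi^0$.
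\end{enumerate}
\end{lemma}

The proof is in Appendix \ref{appA}. We extend analytic maps to complex neighbourhoods without further comment. Identities valid for real arguments persist there.

\subsection{The equations for the level curves}
A \emph{configuration} is a family of maps $\Phi_i=\xi_i+\phi_i$ with disjoint images, where $\phi_i=\phi_i[g_i]$. We associate with it
\[
\Theta_i^a=\Psi\circ\Phi_i^0\circ\Phi_i^{-1},\qquad \omega_i=f_i(\Theta_i^a)=V_i\circ\Phi_i^{-1},\qquad u=K*\sum_l\omega_l,\qquad\bu_i=u\circ\Phi_i .
\]
Each $\omega_i$ is a rearrangement of $U1_{D_i}$. Since $\Psi\in C^{k+1,\alpha}$,
\begin{equation}\label{level}
\|\Theta_i^a-\Psi\|_{C^{k,\beta}(D_i^3)}\le C\|\Phi_i-\Phi_i^0\|_{C^{k,\beta}}
\end{equation}
when the right side is small. The function $\bu_i\in C^{k,\beta}$ is analytic in $(\xi,g)$. For the self-induced part this is Lemma \ref{calc}(d), and between different cores the kernel is rational and nonsingular. Define $H_i$ by
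\[
H_i(0)=0,\qquad dH_i=(\bu_i-\bu_i(0))\wedge d\phi_i .
\]
Up to a constant, $H_i=(G\sum\omega_l-\bu_i(0)\wedge x)\circ\Phi_i$, so the form is exact. Its coefficients lie in $\fM$. Thus $H_i\in F$ is analytic in $(\xi,g)$.

For a time-dependent configuration we define the errors
\[
\cR_i=(1-\Pi)H_i-\mathcal A_i(g_i)\dot g_i,\qquad\lambda_i=\dot\xi_i-\bu_i(0),\qquad\text{where}\quad\mathcal A_i(g_i)\dot g_i=\partial_\theta^{-1}(\dot\phi_i\wedge\partial_\theta\phi_i).
\]
By Lemma \ref{calc}(a), $\mathcal A_i(g_i)$ is a bounded operator on $F_0$, analytic in $g_i$. In particular, no spatial derivative is lost.

Differentiating the area constraint gives $\Pi(\dot\phi_i\wedge\partial_\theta\phi_i)=0$. Hence
\[
(\partial_t\Phi_i-\bu_i-\lambda_i)\wedge\partial_\theta\Phi_i=-\partial_\theta\cR_i .
\]
As $\partial_\theta\Phi_i$ is tangent to the level curves of $\Theta_i^a$, this says that
\begin{equation}\label{transp}
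\partial_t\Theta_i^a+(u+\be)\cdot\nabla\Theta_i^a=0,\qquad\be=\lambda_i-\np(\cR_i\circ\Phi_i^{-1})\quad\text{in }\Phi_i(B).
\end{equation}
The field $\be$ is continuous and divergence free. Therefore $\partial_t\omega_i+\dv((u+\be)\omega_i)=0$ and
\begin{equation}\label{moment}
\frac d{dt}\int x\,\omega_i=\int\omega_iu+m_i\lambda_i+O(\|\cR_i\|_F).
\end{equation}
For a time-independent configuration this reads
\begin{equation}\label{static}
\int\omega_iu=m_i\bu_i(0)+O(\|(1-\Pi)H_i\|_F).
\end{equation}

\begin{lemma}\label{fred}
Consider the configuration of a regular wave $U$ and a variation $\delta\Phi_i=\eta\circ\Phi_i^0$. With $\varphi=-G(\eta\cdot\nabla U)$,
\begin{equation}\label{dH}
\delta H_i=\big(\varphi+\eta\cdot\nabla\Psi-\delta\bu_i(0)\wedge x\big)\circ\Phi_i^0+\mathrm{const}.
\end{equation}
For fixed $\xi_i=\xi_i^0$, the differential of $g\mapsto((1-\Pi)H_i)_i$ at $0$ is the identity plus a compact operator.
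\end{lemma}

\begin{proof}
Put $v=\np\varphi\circ\Phi_i^0$. If $U$ is replaced by any smooth function supported in the cores, differentiation gives
\[
\delta\bu_i=v+\big(\eta\cdot\nabla(K*U)\big)\circ\Phi_i^0 .
\]
Since $\beta<\alpha$, our $U$ is a limit of such functions in $C^{k-1,\beta}$. By Lemma \ref{calc}(d) the formula holds for $U$, and it gives \eqref{dH}.

Suppose that $\eta$ vanishes at the points $\xi_i^0$. The same formula bounds the operator $\eta\mapsto v-v(0)\in\fM^2$ by $C\|U\|_{C^{k-1,\beta}}$. For smooth $U$ this operator is compact, because it maps boundedly into $C^{k,\alpha}$. It is therefore compact in general. Now $\delta H_i-\bn_i\cdot\delta\phi_i$ has differential $(v-v(0))\wedge d\phi_i^0$, and $(1-\Pi)(\bn_i\cdot\delta\phi_i)=\delta g_i$.
\end{proof}

\section{Point Vortex Trajectories for Concentrated Vortices}\label{traj}

Let $W_i$ be radial vortices. We apply Section \ref{scheme} in the fast variables $x/\ve$ and $t/\ve^2$, but dots in this section denote derivatives in $t$. Put
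\[
d\mu_i=V_i\det\nabla\phi_i\,dy,\qquad\hat\phi_i=\phi_i-\frac1{m_i}\int\phi_i\,d\mu_i,\qquad\Phi_i=\frac{Z_i}\ve+\hat\phi_i .
\]
Thus $Z_i$ is the centre of mass of the $i$th core in the original variables. Define
\[
K_{il}=\frac1{m_im_l}\iint K\big(Z_i-Z_l+\ve\hat\phi_i(y)-\ve\hat\phi_l(y')\big)\,d\mu_i(y)\,d\mu_l(y')=K(Z_i-Z_l)+\ve^2\tilde K_{il}.
\]
Let $\mathcal N_i(g_i)$ be the self-induced part of $(1-\Pi)H_i$, and let $-\ve^2\mathcal I_{il}$ be the part induced by the core $l$. By Lemma \ref{radial}, $\mathcal N_i$ has an analytic inverse near $\mathcal N_i(0)=0$. The system to be solved is
\begin{align}
\dot Z_i&=\sum_{l\ne i}m_lK_{il},\label{slow}\\
\mathcal N_i(g_i)&=\ve^2\mathcal A_i(g_i)\dot g_i+\ve^2\sum_{l\ne i}\mathcal I_{il}.\label{fast}
\end{align}
The error in \eqref{fast} is $\cR_i$. By \eqref{moment}, equation \eqref{slow} implies $\lambda_i=O(\|\cR_i\|_F)$.

We have $K_{il}=-K_{li}$. Both $\tilde K_{il}$ and $\mathcal I_{il}$ are holomorphic in small $g$ and in $z=Z_i-Z_l$, on any region $|z_1^2+z_2^2|\ge c_0(1+|z|^2)$, once $\ve$ is small. There, uniformly in $\ve$,
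\begin{equation}\label{inter}
|\tilde K_{il}|\le C(\|g_i\|+\|g_l\|)|z|^{-3},\qquad\|\mathcal I_{il}\|_F\le C|z|^{-2}.
\end{equation}
These bounds follow by Taylor expansion of $K$. For the first we use that $\int\hat\phi_i\,d\mu_i=0$, and that $\tilde K_{il}=0$ at $g=0$ by the mean value property.

\subsection{Travelling waves}\label{waves}
Consider point vortices $Z_i^*$, with $\sum m_i=0$, that translate rigidly with velocity $c^*$. Call this configuration \emph{nondegenerate} if the map
\[
(Z,c)\mapsto\Big(Z_1,\ \sum_im_iZ_i,\ \Big(\sum_{l\ne i}m_lK(Z_i-Z_l)-c\Big)_{i\ge2}\Big)
\]
has an invertible differential at $(Z^*,c^*)$. Every pair is nondegenerate.

Keep $Z_1$ and $\sum m_iZ_i$ fixed. By the implicit function theorem, equations \eqref{fast} with $\dot g=0$, together with $\sum_lm_lK_{il}=c$ for $i\ge2$, have a solution
\[
g=g^\infty=O(\ve^2),\qquad (Z,c)=(Z^*,c^*)+O(\ve^4).
\]
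The linearisation of these equations at this solution is invertible. The equation for $i=1$ follows from $K_{il}=-K_{li}$. So $\cR_i=\lambda_i=0$, and we obtain a travelling wave.

Applied to the pairs $(a_{2j-1},a_{2j})$ of Theorem \ref{conc}, this defines $U_j^\ve$, $c_j$, $g_i^\infty$ and $\Theta_i^\infty=\Gamma_i\circ\Phi_i^0\circ\hat\phi_i[g_i^\infty]^{-1}$.

\subsection{Modified trajectories}
In the setting of Theorem \ref{conc}, and for a small $\kappa\in(0,1)$, let
\[
\Sigma=\{t\in\mathbb C:|\im t|<\kappa(\re t-t_0+\kappa)\},\qquad\jt=2+\re t-t_0,\qquad\|g\|_J=\sup_{t\in J}\jt^2\|g(t)\|.
\]

\begin{lemma}\label{ode}
If $\kappa$ is small, then $\xi^*$ extends holomorphically to $\Sigma$, and the following holds for each $R$ and all small $\ve$. Let $g$ be holomorphic on $J=\Sigma+s$ with $s\ge0$, or continuous on $J=[t_0,\infty)$, and let $\|g-g^\infty\|_J\le R\ve^2$. Then \eqref{slow} has a unique solution $Z=Z[g]$ on $J$ such that
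\[
p_j=Z_{2j-1}-Z_{2j}-a_{2j-1}+a_{2j},\qquad q_j=Z_{2j}-c_jt-a_{2j}
\]
tend to $0$ as $\re t\to\infty$. It is holomorphic if $g$ is, and it satisfies \eqref{Zest}. For two such functions $g,g'$,
\[
\jt|q-q'|+\jt^2|p-p'|\le C\ve^2\|g-g'\|_J .
\]
\end{lemma}

\begin{proof}
The interaction inside a pair cancels in the equation for $p_j$, and every other pair has zero circulation. As long as $p,q$ are bounded and \eqref{inter} applies, we obtain $\dot q=O(|p|+\jt^{-2})$ and $\dot p=O(\jt^{-3})$. By Cauchy's estimates, variations of the right sides obey
\[
|\delta\dot q|\le C\big(|\delta p|+\jt^{-2}|\delta q|+\ve^2\|\delta g\|\big),\qquad
|\delta\dot p|\le C\jt^{-3}\big(|\delta p|+|\delta q|+\ve^2\|\delta g\|\big).
\]
Integrate from $+\infty$ along horizontal lines. For the norm $|q|+\jt^{3/2}|p|$ this is a Volterra equation with the integrable Lipschitz constant $C\jt^{-3/2}$. It has a unique solution for large $\re t$.

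For $\ve=0$ this solution extends $\xi^*$. On compact intervals $\xi^*$ is analytic and collision-free. So it extends to $\Sigma$, within the region where \eqref{inter} holds, if $\kappa$ is small. At the corresponding $(p^*,q^*)$, the right sides for $\ve>0$ and $\ve=0$ differ by $O(\ve^4\jt^{-2})$ in the $q$ equation and by $O(\ve^4\jt^{-3})$ in the $p$ equation. Gronwall's inequality now continues the solution to $J$ and gives both estimates in the above norm. One more integration gives the stated weights.
\end{proof}

\section{First Approximation}\label{approx}

\subsection{General waves}
First take one nondegenerate wave with $\int U=0$. Write $\xi_i=\xi_i^0+\zeta_i$, with $\zeta_1=0$. Let $b\in\R^2$ be a correction to the velocity, and put $w=((g_i)_{i\ge1},(\zeta_i)_{i\ge2},b)$. Using only the velocity induced by this wave, define
\[
\mathcal G(w)=\Big(\big((1-\Pi)H_i\big)_{i\ge1},\ \big(\bu_i(0)-c-b\big)_{i\ge2},\ \int x\Big(\sum_i\omega_i-U\Big)\Big).
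\]
This map is analytic and takes values in the same space as $w$, and $\mathcal G(0)=0$.

\begin{lemma}
The operator $D\mathcal G(0)$ is invertible.
\end{lemma}

\begin{proof}
By Lemma \ref{fred} it is a compact perturbation of the identity. Let $w$ lie in its kernel, with displacement $\eta$. The area constraint shows that $\eta$ has zero flux through the level curves. We have $\delta\bu_i(0)=b$ for $i\ge2$. Since $\sum_i\int\omega_iu=0$ for every configuration, \eqref{static} gives $\sum m_i\,\delta\bu_i(0)=0$. As $\sum m_i=0$ and $m_1\ne0$, also $\delta\bu_1(0)=b$.

By \eqref{dH}, $\eta$ is a steady deformation that preserves the impulse. Hence $b=0$ and $(\eta-a)\cdot\nabla\Psi=0$. At a nondegenerate critical point this forces $\zeta_i=\eta(\xi_i^0)=a$. So $a=\zeta_1=0$, and $g_i=(1-\Pi)(\bn_i\cdot\eta\circ\Phi_i^0)=0$.
\end{proof}

Now take the $N$ waves of Theorem \ref{main}, and let $w$ and $\mathcal G$ collect their unknowns and maps. We translate the $j$th wave by
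\[
A_j(t)=a_j+c_jt+\tilde a_j(t),\qquad\tilde a_j(t)=-\int_t^\infty b_j .
\]
We impose $\cR_i=0$ for all cores, and $\lambda_i=0$ for all but the first core of each wave. The omitted equation is replaced by the balance of impulse of the wave. The resulting system is
\begin{equation}\label{sys}
\mathcal G(w)=\mathcal M(w)\dot w+\mathcal I(t,\tilde a,w)-\int_t^\infty\mathcal J(s,\tilde a(s),w(s))\,ds .
\end{equation}
If the superscript ``ext'' denotes the contribution of the other waves, the components belonging to one wave are
\begin{gather*}
\mathcal M(w)\dot w=\big(\mathcal A_i(g_i)\dot g_i,\ \dot\zeta_i,\ 0\big),\qquad
\mathcal I=-\big((1-\Pi)H_i^{\rm ext},\ \bu_i^{\rm ext}(0),\ 0\big),\\
\mathcal J=\Big(0,\ 0,\ \sum_i\int\omega_iu^{\rm ext}\Big).
\end{gather*}
In $\mathcal I$ and $\mathcal J$ the kernel is evaluated at $(c_j-c_l)t+O(1)$, and each wave has zero circulation for all $w$. These maps are therefore holomorphic for large complex $t$, $|\tilde a|<1$ and small $w$, with
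\begin{equation}\label{IJ}
\|\mathcal I\|\le C|t|^{-2},\qquad|\mathcal J|\le C|t|^{-3}.
\end{equation}

\begin{proposition}\label{app1}
There are $\delta,C>0$ and a smooth real curve $w(t)$, defined for large $t$, such that $\|w(t)\|\le Ct^{-2}$ and $\|\cR_i\|_F+|\lambda_i|\le Ce^{-\delta t}$ for all cores.
\end{proposition}

\begin{proof}
Let $\mathcal T(w)$ be $\mathcal G^{-1}$ applied to the right side of \eqref{sys}, with integrals taken along horizontal lines. For $T\ge h\ge1$, and for $w$ holomorphic in $\re t>T+nh$, put
\[
\|w\|_n=\sup_{\re t>T+nh}(\re t)^2\|w(t)\|.
\]
Then $|\tilde a|\le\|w\|_n/\re t$, and Cauchy's formula gives $\|\dot w\|_{n+1}\le4h^{-1}\|w\|_n$. By \eqref{IJ}, $\|\mathcal T(0)\|_0\le C_0$ with $C_0$ independent of $h$ and of large $T$. The derivatives of $\mathcal I,\mathcal J$ in $(\tilde a,w)$ also obey \eqref{IJ}. Hence, if $\|w\|_n,\|w'\|_n\le2C_0$,
\[
\|\mathcal T(w)-\mathcal T(w')\|_{n+1}\le C\big(h^{-1}+T^{-1}\big)\|w-w'\|_n\le\tfrac12\|w-w'\|_n,
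\]
once $h$ and $T$ are fixed large enough. The iterates $w^0=0$, $w^{n+1}=\mathcal T(w^n)$ are real for real $t$ and satisfy $\|w^{n+1}-w^n\|_{n+1}\le2^{-n}C_0$.

Let $\chi$ be smooth, with $\chi=0$ on $(-\infty,0]$ and $\chi=1$ on $[1,\infty)$. For real $t\ge T+3h$ put
\begin{equation}\label{glue}
w(t)=w^1(t)+\sum_{n\ge1}\chi\big(t-T-(n+2)h\big)\,(w^{n+1}-w^n)(t).
\end{equation}
On $[T+(n+2)h,\infty)$, the differences $w-w^n$ and $w-w^{n+1}$ and their first derivatives are $O(2^{-n}t^{-2})$. So $w$ solves \eqref{sys} up to $O(e^{-\delta t})$, where $\delta=h^{-1}\log2$. The same is true of the time derivative of the impulse equation. This bounds all $\cR_i$, and all $\lambda_i$ but one in each wave. Summing \eqref{moment} over the cores of a wave gives $\sum m_i\lambda_i=O(e^{-\delta t})$, which bounds the remaining one.
\end{proof}

\subsection{Concentrated vortices}

\begin{proposition}\label{app2}
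In the setting of Theorem \ref{conc} there are $\delta,C>0$ with the following property. For small $\ve$ there is a smooth real $g$ on $J=[t_0,\infty)$ such that $\|g-g^\infty\|_J\le C\ve^2$ and, with $Z=Z[g]$,
\[
\|\cR_i\|_F+|\lambda_i|\le C\exp\big(-\delta\ve^{-2}(t-t_0+\kappa)\big).
\]
\end{proposition}

\begin{proof}
Let $\mathcal T(g)$ be obtained by applying $\mathcal N_i^{-1}$ to the right side of \eqref{fast}, with $Z=Z[g]$. Write $\|\cdot\|_n$ for the norm on $\Sigma+nh\ve^2$. The distance from $\Sigma+h\ve^2$ to $\partial\Sigma$ is at least $\kappa h\ve^2/2$. Hence $\|\ve^2\dot g\|_{n+1}\le Ch^{-1}\|g-g^\infty\|_n$, and similarly for differences.

The term $\mathcal I_{il}$ depends only on $(p,g)$ if $i$ and $l$ belong to one pair, and it is $O(\jt^{-2})$ otherwise. Lemma \ref{ode} therefore gives $\|\mathcal T(g^\infty)-g^\infty\|_0\le C_0\ve^2$. On the ball of radius $2C_0\ve^2$ about $g^\infty$ it gives
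\begin{equation}\label{contr}
\|\mathcal T(g)-\mathcal T(g')\|_{n+1}\le C(h^{-1}+\ve^2)\|g-g'\|_n\le\tfrac12\|g-g'\|_n,
\end{equation}
for a large $h$ independent of $\ve$. Iterate from $g^0=g^\infty$. Glue the iterates $g^n$ as in \eqref{glue}, using the cutoffs $\chi(\ve^{-2}(t-t_0+\kappa)-(n+2)h)$. The bound for $\cR_i$ follows as before, since $Z[g](t)$ depends only on the values of $g$ at later times. Finally $\lambda_i=O(\|\cR_i\|_F)$ by \eqref{slow}.
\end{proof}

\section{Constructing Solutions on $[0,T]$}\label{full}

In this section $U_1,\dots,U_N$ are arbitrary regular waves. Near the $j$th wave we use the coordinate $x-A_j(t)$ and subtract $\dot A_j$ from the fluid velocity. We write $D^m$ for the disjoint union of all the $D_i^m$. On it, $U$, $\Psi$, $f$ and $X=\np\Psi$ are defined core by core.

\begin{proposition}\label{shadow}
Given $\delta>0$, there are $\sigma,\nu,\ell>0$ with the following property. Let $A_j\in C^1([0,\infty))$ and $\Theta^a\in C^1(D^3\times[0,\infty))$. Let $\omega^a$ be the corresponding function \eqref{form}, and $u^a$ its velocity. Suppose that
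\[
\|\Theta^a-\Psi\|_{C^{k,\beta}(D^3)}\le\sigma,\qquad|\dot A_j-c_j|\le\sigma,\qquad|A_j-A_l|\ge\sigma^{-1}\quad(j\ne l).
\]
Suppose also that $\partial_t\Theta^a+(u^a+\be)\cdot\nabla\Theta^a=0$, where $\be$ is continuous and divergence free, and $|\be|\le\sigma_0e^{-\delta t}$ with $0<\sigma_0\le\sigma$. Then for every $T\in\ell\mathbb N$, equation \eqref{euler} has a solution of the form \eqref{form} on $[0,T]$, with the same $A_j$, such that
\[
\|\Theta(t)-\Theta^a(t)\|_{C^{k,\beta/2}(D^0)}\le(\sigma_0e^{-\delta t})^\nu .
\]
\end{proposition}

The number $\sigma$ is chosen last. Below, $o(1)$ denotes a quantity that tends to $0$ with $\sigma$, uniformly in $T$ and in the data.

\subsection{The linearised equation}
Let $\cH=\{\dv(1_{D^3}v):v\in L^2(D^3;\R^2)\}$, with the quotient norm $\|\cdot\|$. This Hilbert space is dual to $H^1(D^3)$ modulo locally constant functions. If $d_j$ is the part of $d\in\cH$ on the $j$th wave, then $\|K*d_j\|_{L^2(\R^2)}\le\|d\|$. Define
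\[
\mathcal Kd=-\sum_j\dv(U_j\,K*d_j).
\]
Let $\sT(t)$ be the push-forward by the flow of $X$, and let $\sS(t)$ be the group that solves $\partial_td+\dv(Xd)=\mathcal Kd$.

\begin{lemma}\label{linear}
The flow of $X$ on $D^3$ has differential $O(1+|t|)$, so that $\|\sT(t)\|\le C(1+|t|)$. The operator $\mathcal K$ is compact. There are $\mu\in(0,\delta/2)$ and a finite rank projection $P$, commuting with $\sS$, such that for $Q=1-P$
\begin{equation}\label{dich}
e^{\mu t}\|\sS(t)P\|+e^{-\mu t}\|\sS(-t)Q\|\to0\quad\text{as }t\to+\infty .
\end{equation}
There is a linear map $p\mapsto\varphi_p$ from $P\cH$ to $C_c^\infty(\operatorname{int}D^3)$ with $-P\dv(U\np\varphi_p)=p$.
\end{lemma}

\begin{proof}
In each core $|X|^2$ is comparable to $|\Psi-\Psi(\xi_i^0)|$. Hence $|X|$ varies by a bounded factor along any orbit. The flow preserves $X$ and area. In the frame $(X,X^\perp)/|X|$ its differential is therefore triangular, with uniformly bounded diagonal entries. Composing unit time steps shows that the remaining entry grows at most linearly.

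If $U$ is replaced by a smooth function, then $\mathcal K$ maps $\cH$ boundedly into $L^2$, and is compact. Uniform approximation gives compactness in general. By Duhamel's formula $\sS(t)-\sT(t)$ is compact. Since $\sT(-1)$ has spectral radius at most $1$, the spectrum of $\sS(-1)$ in $|z|>1$ consists of isolated eigenvalues of finite multiplicity. Choose $\mu$ so that none has modulus $e^\mu$, and let $P$ be the spectral projection for $|z|>e^\mu$. This gives \eqref{dich}.

Let $\cH_0$ be the closure of $\{\dv(U\np\varphi):\varphi\in C_c^\infty(\operatorname{int}D^3)\}$. It is invariant under $\sT$ and contains the range of $\mathcal K$. So it contains the range of $\sS(t)-\sT(t)$. For $p\in P\cH$ we obtain
\[
\operatorname{dist}(p,\cH_0)\le\|\sT(-t)\sS(t)p\|\to0\quad\text{as }t\to\infty .
\]
Thus $P\cH\subset\cH_0$. Having finite rank, $P$ maps any dense subspace of $\cH_0$ onto $P\cH$.
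\end{proof}

\subsection{Terminal data and a priori estimates}
Put $\rho(t)=\sigma_0^{1/2}e^{-\mu t}$. For $p\in P\cH$ with $\|p\|\le2\rho(T)$, let $\Xi_s$ be the flow of $\np\varphi_p$. Let $\omega$ be the solution of \eqref{euler} with $\omega(T)=\omega^a(T)\circ\Xi_{-1}$. Denote its velocity by $u$, and put $d=\omega-\omega^a$. Then
\[
d(T)=-\int_0^1\dv\big((\omega^a(T)\circ\Xi_{-s})\np\varphi_p\big)\,ds=-\dv(U\np\varphi_p)+o(1)\rho(T).
\]
Hence, for a fixed constant $C_1\ge1$,
\begin{equation}\label{term}
Pd(T)=p+o(1)\rho(T),\qquad\|Qd(T)\|\le C_1\rho(T).
\end{equation}
Fix a smooth cutoff $\chi$ that equals $1$ on $D^2$ and vanishes near $\partial D^3$. Put $\tilde u=X+\chi(u-X)$.

\begin{lemma}\label{reg}
There is $\nu'>0$ such that the following holds for any fixed $C_2$ and small $\sigma$. Suppose that on $[t_*,T]$ the function $\omega$ is supported in $D^3$ and $\|d\|\le C_2\rho$. Then on this interval $\omega$ is supported in $D^0$, it equals $f(\Theta)$ there, and
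\[
\|\Theta-\Theta^a\|_{C^{k,\beta/2}(D^0)}\le\rho^{\nu'},\qquad\|\tilde u-X\|_{C^1(D^3)}=o(1).
\]
\end{lemma}

\begin{proof}
The field $v=K*d$ satisfies $\|v\|_\infty\le C\|v\|_{L^2}^{1/2}\|d\|_\infty^{1/2}\le C\rho^{1/2}$. Along a trajectory of $u$,
\begin{equation}\label{drift}
\frac d{dt}\Theta^a=(v-\be)\cdot\nabla\Theta^a=O(\rho^{1/2}),
\end{equation}
and the time integral of the right side is $o(1)$. So $\Psi$ changes by $o(1)$ along trajectories. The support of $\omega$ therefore stays in the interior of $D^0$. For $m=0,1$, a trajectory that meets $D^m$ stays in $D^{m+1}$ during $[t_*,T]$.

Let $Y_{t,s}$ be the flow of $\tilde u$ from time $t$ to time $s$. On $D^0$ we have $\omega=f(\Theta)$, where $\Theta(t)=\Theta^a(T)\circ\Xi_{-1}\circ Y_{t,T}$. We argue by continuity, assuming that $\|\Theta-\Theta^a\|_{C^{k,\beta/2}}\le1$ on $[t,T]$. Then $\omega$ is bounded in $C^{k-1,\alpha}$ and $\tilde u$ in $C^{k,\alpha}$. By interpolation, $\tilde u-X=o(1)$ in $C^1$.

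Over any fixed time span, $Y$ is therefore $C^1$-close to the flow of $X$, whose differential grows at most linearly. Taking a long span and iterating, we get $|\nabla Y_{t,s}|\le Ce^{\kappa'|s-t|}$ for any prescribed $\kappa'>0$. The higher derivatives of $Y$, and their differences, solve the variational equation with sources controlled by lower derivatives. After renaming $\kappa'$, this gives $\|Y_{t,s}\|_{C^{k,\alpha}}\le Ce^{\kappa'|s-t|}$.

Let $s_n=\min(t+n,T)$, and put
\[
\mathsf E_n=\Theta^a(s_{n+1})\circ Y_{s_n,s_{n+1}}-\Theta^a(s_n),\qquad\mathsf E_*=\Theta^a(T)\circ\Xi_{-1}-\Theta^a(T).
\]
Then
\[
\Theta(t)-\Theta^a(t)=\mathsf E_*\circ Y_{t,T}+\sum_{n:\,s_n<T}\mathsf E_n\circ Y_{t,s_n}.
\]
On $D^1$, the function $\mathsf E_n$ is bounded in $C^{k,\beta}$, and it is $O(\rho(s_n)^{1/2})$ by \eqref{drift}. Interpolation gives $\|\mathsf E_n\|_{C^{k,\beta/2}(D^1)}\le C\rho(s_n)^{2\nu'}$, with $\nu'=\beta/(8k+8\beta)$. The same holds for $\mathsf E_*$ with $\rho(T)$. If $(k+1)\kappa'<\mu\nu'$, the right side above is at most $C\rho(t)^{2\nu'}\le\rho(t)^{\nu'}$ in $C^{k,\beta/2}(D^0)$. This closes the argument.
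\end{proof}

\subsection{Proof of Proposition \ref{shadow}}
\emph{Step I: one time step.} Suppose that the hypothesis of Lemma \ref{reg} holds on $[s,T]$, where $s\ge\ell$, and that
\begin{equation}\label{box}
\|Pd(s)\|\le\rho(s),\qquad\|Qd(s)\|\le C_1\rho(s).
\end{equation}
While the lemma applies,
\[
\partial_td+\dv(\tilde ud)=\mathcal K_td+\dv(\omega^a\be),\qquad\mathcal K_td=-\dv(\omega^aK*d).
\]
The forcing is $o(1)\rho$ in $\cH$. Since $\omega^a-U=o(1)$ uniformly and the waves are far apart, $\|\mathcal K_t-\mathcal K\|=o(1)$. Gronwall's inequality gives $\|d\|\le C(\ell)\rho$ on $[s-\ell,s]$, with $C(\ell)$ independent of $C_2$. Choose $C_2>C(\ell)$. By continuity, the lemma applies on $[s-\ell,T]$.

Let $\tilde\sS$ and $\tilde\sT$ be the propagators from $s$ to $s-\ell$ of the homogeneous equation, with and without $\mathcal K_t$. As $\sigma\to0$, the flow of $\tilde u$ converges in $C^1$ to that of $X$. So the transport propagators and their adjoints converge strongly. Their products with the compact operator $\mathcal K$, on either side, then converge in norm. The Dyson series gives
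\[
\tilde\sS=\sS(-\ell)+\mathsf D+o(1),\qquad\mathsf D=\tilde\sT-\sT(-\ell),
\]
in operator norm. The operator $\mathsf D$ need not be small. However, $\|\mathsf D\|\le C(1+\ell)$ with $C$ independent of $\ell$, and $\|P\mathsf D\|=o(1)$ because $P$ has finite rank.

Let $\Lambda=e^{-\mu\ell}\sS(-\ell)|_{P\cH}$. By \eqref{dich} we can fix $\ell$, before $C_2$ and $\sigma$, so that
\[
\|\Lambda p\|\ge4\|p\|,\qquad\|\sS(-\ell)Q\|+C(1+\ell)\|Q\|\le\tfrac14e^{\mu\ell}.
\]
Then \eqref{box} implies
\begin{equation}\label{step}
\|Qd(s-\ell)\|\le C_1\rho(s-\ell),\qquad\frac{Pd(s-\ell)}{\rho(s-\ell)}=\Lambda\frac{Pd(s)}{\rho(s)}+o(1).
\end{equation}

\emph{Step II: choice of $p$.} If $P=0$, we simply iterate \eqref{step}. Otherwise write $T=M\ell$, and define
\[
\mathcal P_n(p)=\frac{Pd(n\ell)}{\rho(n\ell)},\qquad O_{M+1}=\{p:\|p\|<2\rho(T)\},\qquad O_n=\{p\in O_{n+1}:\|\mathcal P_n(p)\|<1\}.
\]
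We claim the following for $n=M,\dots,0$. On $\overline{O_n}$, Lemma \ref{reg} applies on $[n\ell,T]$ and \eqref{box} holds at $s=n\ell$. Moreover, $\|\mathcal P_n\|=1$ on $\partial O_n$ and $\deg(\mathcal P_n,O_n,0)\ne0$.

For $n=M$ this follows from \eqref{term}. Assume it for $n$. By Step I and continuous dependence on the data, $\mathcal P_{n-1}$ is defined and continuous on $\overline{O_n}$, and it equals $\Lambda\mathcal P_n+o(1)$. So $\|\mathcal P_{n-1}\|\ge3$ on $\partial O_n$, and $\mathcal P_{n-1}$ has nonzero degree on $O_n$. Thus $\overline{O_{n-1}}\subset O_n$, and excision gives the claim for $n-1$.

In particular $O_0$ is not empty. For $p\in O_0$, Lemma \ref{reg} proves the proposition with $\nu=\nu'\mu/\delta$. \qed

\section{Proof of the Theorems}\label{proofs}

\subsection{Existence}
Let $T\to\infty$ in Proposition \ref{shadow}. The functions $\Theta$ are bounded in $C^{k,\beta/2}$, and they are uniformly Lipschitz in time because they are transported. By the Arzel\`a--Ascoli theorem, a subsequence converges in $C^k$, locally uniformly in time. The conclusion of the proposition therefore holds on $[0,\infty)$.

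For Theorem \ref{main}, apply this to the configuration of Proposition \ref{app1}, with the origin of time moved to a large $T_0$. The hypotheses follow from \eqref{level} and \eqref{transp}. Since $\|w\|\le Ct^{-2}$ and $\Theta-\Theta^a$ decays exponentially, we obtain \eqref{mainest}.

For Theorem \ref{conc}, use the variables $x/\ve$ and $\tau=(t-t_0)/\ve^2$. Regard the $W_i$ as $2N$ waves with velocity zero, and take $A_i=Z_i/\ve$ from Proposition \ref{app2}. Then
\[
\frac{dA_i}{d\tau}=O(\ve),\qquad|A_i-A_l|^{-1}=O(\ve),\qquad\|\Theta_i^a-\Gamma_i\|_{C^{k,\beta}}=O(\ve^2),\qquad\sigma_0=Ce^{-\delta\kappa/\ve^2}.
\]
So the hypotheses hold on $\tau\ge0$ for small $\ve$. The correction $(\sigma_0e^{-\delta\tau})^\nu$ is at most $\ve^2\jt^{-2}$, and $\|\Theta_i^a-\Theta_i^\infty\|_{C^{k-1}}\le C\|g_i-g_i^\infty\|$. This proves \eqref{concest}, while \eqref{Zest} is in Lemma \ref{ode}. The stability of $U_j^\ve$ is proved in Proposition \ref{pairs}.

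\subsection{Uniqueness}
Assume that the waves are stable. Construct $\omega$ using slightly enlarged cores, and let $\tilde\omega$ be any solution as in the last sentence of Theorem \ref{main}. For large $t$, the parts of $\tilde\omega$ in the different cores are transported separately. By the $L^1$ convergence, each is equimeasurable with the corresponding part of $\omega$.

Let $\omega_j$ and $\tilde\omega_j$ now denote the whole $j$th waves, in the coordinate $x-A_j(t)$. Put $\hat\omega_j=\tilde\omega_j(\cdot+b_j)$ and $d_j=\hat\omega_j-\omega_j$. We choose $b_j(t)$ so that $d_j$ has zero first moment on the first core. With $\|\cdot\|$ the $L^2$ norm, $z=\|d\|+|b|$ tends to $0$. Define
\[
\mathcal C_j=-\int\Theta\,d_j,\qquad\mathcal F_j=\mathcal C_j-\frac12\int d_j\,Gd_j,\qquad\mathbf p_j=\int x\,d_j .
\]

\emph{Step I: coercivity.} We claim that for some $M$ and all large $t$,
\begin{equation}\label{coerc}
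\|d\|^2\le M\mathcal E,\qquad\text{where }\mathcal E=\sum_j\big(\mathcal F_j+M|\mathbf p_j|^2\big).
\end{equation}
Drop the index $j$. We may assume that $0\le f'\le L$. On each core let $\mathfrak f'=f$, and let $\mathfrak f^*$ be the Legendre transform of $\mathfrak f$. Equimeasurability gives $\int\mathfrak f^*(\hat\omega)=\int\mathfrak f^*(\omega)=\int(\omega\Theta-\mathfrak f(\Theta))$. By Young's inequality, for every bounded $\psi$,
\begin{equation}\label{young}
\int d\,\psi\le\mathcal C+\int\big(\mathfrak f(\Theta+\psi)-\mathfrak f(\Theta)-f(\Theta)\psi\big).
\end{equation}
The choice $\psi=d/L$ gives $\|d\|^2\le2L\mathcal C$.

If the claim fails, there are a wave and times $t_n\to\infty$ at which $\mathcal F+n|\mathbf p|^2<\mathcal C/n$. Then $0<\mathcal C\to0$, and a subsequence of $d/\sqrt{\mathcal C}$ converges weakly in $L^2$ to some $\phi$. We obtain $\int x\phi=\int_{D_1}x\phi=0$ and $\int\phi\,G\phi\ge2$. For $h\in C^1$, equimeasurability and Taylor's formula give $\int_{D_i}h(\omega)d=O(\|d\|^2)$. Hence $\int_{D_i}\phi\,h(U)=0$.

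Replacing $\psi$ by $\sqrt{\mathcal C}\psi$ in \eqref{young}, we find $\int\phi\psi\le1+\frac12\int f'(\Psi)\psi^2$ for all bounded $\psi$. That is, $\int\phi^2/f'(\Psi)\le2$. This contradicts \eqref{stable}.

\emph{Step II: evolution.} The functions $\omega_j$ and $\Theta$ are transported by $u_j=K*\omega_j+v_j$, where $v_j$ is the velocity of the other waves minus $\dot A_j$. By \eqref{mainest},
\[
u_j-\np\Theta=O(t^{-2}),\qquad v_j+c_j=O(t^{-2}),\qquad\nabla v_j=O(t^{-3}).
\]
Write the velocity that transports $\hat\omega_j$ as $u_j+K*d_j+r_j$. All $d_l$ and $\hat\omega_l$ have mean zero. So there is a vector $\bar r_j(t)$ such that, on the cores,
\[
r_j=\bar r_j+O(t^{-3}z),\qquad\bar r_j+\dot b_j=O(t^{-2}z).
\]
Differentiating $\int_{D_1}x\,d_j=0$ gives $|\bar r_j|\le C(\|d\|+t^{-3}z)$. Consequently
\begin{equation}\label{mod}
|\dot b|\le C(\|d\|+t^{-2}|b|),\qquad|\dot{\mathbf p}_j|=\Big|\int(d_jv_j+\hat\omega_jr_j)\Big|\le Ct^{-3}z .
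\end{equation}

Drop $j$ again. Since $\omega=f(\Theta)$, we have $\int\omega\,v\cdot\nabla\Theta=0$ for every divergence free $v$. Therefore
\[
\frac d{dt}\int\Theta\,d=\int d\,(K*d+r)\cdot\nabla\Theta,\qquad\frac12\frac d{dt}\int d\,Gd=\int(d\,u+\hat\omega\,r)\cdot\nabla Gd,
\]
and so
\[
\dot{\mathcal F}=\int d\,(\np\Theta-u)\cdot\nabla Gd-\int r\cdot\big(d\,\nabla\Theta+\hat\omega\,\nabla Gd\big).
\]
The constant $\bar r$ multiplies $\int d\,\nabla(\Theta-G\omega)$. This is $O(t^{-2}\|d\|)$, because $\np(\Theta-G\omega)=-c+O(t^{-2})$ and $\int d=0$. With \eqref{coerc} and \eqref{mod} we obtain
\[
|\dot{\mathcal E}|\le Ct^{-2}\mathcal E+Ct^{-3}|b|\,\mathcal E^{1/2}.
\]
Let $b^*(t)=\sup_{s\ge t}|b(s)|$. Since $\mathcal E\to0$, integration from infinity gives $\mathcal E^{1/2}\le Ct^{-2}b^*$. Then \eqref{mod} gives $b^*\le Ct^{-1}b^*$. Thus $b=0$ and $d=0$ for large $t$, and $\tilde\omega=\omega$ by uniqueness for the Cauchy problem. This completes the proof of Theorems \ref{main} and \ref{conc}. \qed

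\subsection{Proof of Corollary \ref{match}}
Average $\mathcal D$ over $O(2)$, and use $-\mathcal D$ for the profile $-W$. The system \eqref{slow}--\eqref{fast} then respects the reflection and reversal symmetries of \eqref{euler}, and the iterates in Proposition \ref{app2} describe odd-odd configurations.

Fix $n=\lfloor\kappa/(h\ve^2)\rfloor-3$. By \eqref{Zest}, the points $Z=Z[g^n]$ lie on the diagonals at some time $t_\ve=O(\ve^4)$. On the rectangle $|\re t-t_\ve|<T+1$, $|\im t|<\kappa/2$, the pair $(Z,g^n)$ solves \eqref{slow} exactly and \eqref{fast} up to $O(2^{-n})$. So does its image $(Z',g')$ under the map $(x_1,x_2,t)\mapsto(x_2,x_1,2t_\ve-t)$, with the two vortices off the diagonal $x_1=x_2$ relabelled. Both $g^n$ and $g'$ are $O(\ve^2)$, and $Z(t_\ve)=Z'(t_\ve)$.

On each concentric rectangle, Gronwall's inequality gives $\sup|Z-Z'|\le C\ve^2\sup\|g^n-g'\|$. As in \eqref{contr}, shrinking the rectangle by $\kappa h\ve^2/2$ halves $\sup\|g^n-g'\|$, up to an error $O(2^{-n})$. We can repeat this a number of times of order $\ve^{-2}$. The two configurations are thus exponentially close for real $|t-t_\ve|\le T$. The glued function $g$ differs from $g^n$ by $O(2^{-n})$, and $\Theta-\Theta^a$ is exponentially small. The corollary follows because $f$ is H\"older continuous. \qed

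\appendix

\section{Charts and Function Spaces}\label{appA}

\emph{Existence of the chart \eqref{chart}.} Apply the Morse lemma to the Taylor polynomial of $\Psi$ of degree $k+1$. In the resulting smooth local coordinates, $|\Psi-\Psi(\xi^0)|=|x|^2+S(x)$, where $S\in C^{k+1,\alpha}$ vanishes to order $k+1+\alpha$. Then $y=x(1+S/|x|^2)^{1/2}$ is a $C^{k,\alpha}$ chart, of class $C^{k+1,\alpha}$ away from $0$, in which $|\Psi-\Psi(\xi^0)|=|y|^2$.

By interpolating with a multiple of $\nabla\Psi$, extend the field $y\cdot\nabla_y$ to a field $v$ on the core with $v\cdot\nabla\Psi=2(\Psi-\Psi(\xi^0))$. Continue the chart along the flow of $v$, and rescale. For a radial vortex a dilation suffices, since $\nabla\Gamma=-x\int_0^1W(sx)s\,ds$.

\begin{proof}[Proof of Lemma \ref{calc}]
(a) Let $\varpi=a\,db$, and let $\iota$ denote contraction with $\partial_\theta$. The forms $\varpi$ and $\iota\,d\varpi=\partial_\theta a\,db-\partial_\theta b\,da$ have coefficients in $\fM$. For an affine function $w(\vartheta)$, Cartan's formula gives, in distributions,
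\[
d\int_0^{2\pi}w\,R_\vartheta^*(\iota\varpi)\,d\vartheta=\big(w(2\pi)-w(0)\big)\varpi-\int_0^{2\pi}R_\vartheta^*\big(w'\varpi+w\,\iota\,d\varpi\big)\,d\vartheta .
\]
The right side has coefficients in $\fM$, and $\iota\varpi=a\,\partial_\theta b$.

(b) Boundedness follows from the product rule. Let $g\in F$, and write $\nabla g=M(y)y$ with $M\in C^{k-1,\beta}$. Taylor expansion of $M$ gives a unique polynomial $P_g$, with terms of degrees $2$ to $k+1$, such that
\[
\|(g-P_g)(s\,\cdot)\|_{C^{k,\beta}(\{1/2\le|y|\le1\})}\le Cs^{k+1+\beta}\|g\|_F,\qquad0<s\le1.
\]
The matrix $\nabla\bn(0)$ is invertible. Solving degree by degree, we find a polynomial field $\eta_g\in E$ of degree at most $k$, linear in $P_g$, with $P_{\bn\cdot\eta_g}=P_g$. Put
\[
\mathcal Dg=\eta_g+(g-\bn\cdot\eta_g)\frac{\bn}{|\bn|^2}.
\]
The last term obeys the displayed estimate with $s^{k+\beta}$ on the right. It therefore belongs to $E$.

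(c) Define $\mathsf j$ by $\eta\wedge\partial_\theta\phi^0=\mathsf j\,\bn\cdot\eta$ for all $\eta$. Taking $\eta=y\cdot\nabla\phi^0$ gives $\mathsf j=\det\nabla\phi^0/\Omega$. So $\tau=\Pi\mathsf j$ lies in $C^{k-1,\alpha}$ and has no zeros. By (a), the area constraint is a bounded quadratic map into the radial elements of $F$. Its derivative in $\varrho$ at $0$ is $\varrho\mapsto2\tau\varrho$. The inverse is bounded because
\[
\nabla(\varrho/\tau)=2\tau^{-1}\nabla\varrho-\tau^{-2}\nabla(\tau\varrho).
\]
The analytic implicit function theorem now applies.

(d) By the disc theorem, $\phi^0$ extends to a $C^{k,\beta}$ diffeomorphism of $\R^2$ that is the identity outside a large disc $B'$. Extend $\phi-\phi^0$ by a bounded linear extension operator, with support in $B'$. Let $\mathcal X$ be the space of $C^{k,\beta}$ fields on $\R^2$ that vanish at infinity and are divergence and curl free outside $B'$. Define
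\[
L_\phi v=\big((\dv,\operatorname{curl})(v\circ\phi^{-1})\big)\circ\phi .
\]
This operator maps $\mathcal X$ to pairs of $C^{k-1,\beta}$ functions supported in $B'$. Its coefficients are the entries of $(\nabla\phi)^{-1}$, so it is analytic in $\phi$. For real $\phi$ it is conjugate to $(\dv,\operatorname{curl})$, which is an isomorphism by the Schauder estimates and Liouville's theorem. The map in (d) is $V\mapsto L_\phi^{-1}(0,V)|_B$.
\end{proof}

\section{Linearisation Around a Radial Vortex}

\begin{lemma}\label{radial}
For every radial vortex, $D\mathcal N(0)$ is invertible on $F_0$.
\end{lemma}

\begin{proof}
By Lemma \ref{fred} it suffices to prove injectivity. Let $\eta$ be the displacement of an element of the kernel, and let $h=\eta\cdot x/|x|$. We use polar coordinates in $x$, so that $|h|+r|\nabla h|\le Cr$. The function $s=-\Gamma'$ has no zeros on $(0,\infty)$. With $\Delta_m=\partial_r^2+r^{-1}\partial_r-m^2r^{-2}$, we have $\Delta_1s=W'$.

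By \eqref{dH}, there is $b$ such that $\psi=-G(hW')-b\wedge x$ has Fourier modes $\psi_m=sh_m$ in the core, for all $m\ne0$. Use this relation to extend $h_m$ to all $r>0$. Then $\Delta_m(sh_m)=h_m\Delta_1s$ in distributions, that is,
\[
(rs^2h_m')'=(m^2-1)\,\frac{s^2h_m}r .
\]
Both $rs^2h_m'$ and $h_m$ tend to $0$ as $r\to0$. For $|m|=1$ this gives $h_m=0$. For $|m|\ge2$, $h_m$ is a multiple of $r^{1-|m|}$ outside the core. Multiplying by $\bar h_m$ and integrating again gives $h_m=0$. So $\eta\cdot\nabla\Gamma$ is radial, and the kernel element vanishes.
\end{proof}

\section{Spectral Properties of Concentrated Waves}

\begin{lemma}\label{stabnd}
A stable wave is nondegenerate.
\end{lemma}

\begin{proof}
Let $\eta$ be a steady deformation that preserves the impulse, and put $\phi=-f'(\Psi)\,\eta\cdot\nabla\Psi$. After subtracting a constant vector from $\eta$, we have $\int_{D_1}x\phi=0$. By the flux condition, $\phi$ is orthogonal on each core to all functions of $\Psi$. Testing \eqref{steady} with $\phi$ gives equality in \eqref{stable}, so $\phi=0$. On a level curve where $f'\ne0$, the function $b\wedge x$ is then constant. Hence $b=0$, and so $\eta\cdot\nabla\Psi=0$.
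\end{proof}

\begin{proposition}\label{pairs}
Let $\ve$ be small.
\begin{enumerate}
\item[(a)] The waves of Section \ref{waves} satisfy Definition \ref{def} with $k=1$. When constructed with $k=1$, they are nondegenerate.
\item[(b)] If the $f_i$ are $C^1$ and nondecreasing, the pairs $U_j^\ve$ are stable. So are the pairs of \cite{DDMPpair,DDMP}.
\end{enumerate}
\end{proposition}

\begin{proof}
We work in the variable $x/\ve$ and write $\Psi_\ve$ for the relative stream function.

(a) Up to constants, $\Psi_\ve\circ\Phi_i=H_i$ is radial and is within $O(\ve^2)$ of $\Gamma_i\circ\Phi_i^0$ in $F$. For radial $g\in F$, the function $r^{-1}\partial_rg$ is continuous and bounded by $C\|g\|_F$. So $\Psi_\ve$ has one critical point in $\Phi_i(B)$, which is nondegenerate. Moreover $\Theta_i^\infty=h_i(\Psi_\ve)$, with $h_i\in C^1$ and $h_i'=1+O(\ve^2)$. The wave is therefore regular, with nonlinearities $f_i\circ h_i$.

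Let $\eta$ be a steady deformation that preserves the impulse. The operator $g\mapsto(\nabla\Psi_\ve\circ\Phi_i)\cdot\mathcal Dg$ is close to the identity on $F$. Hence, up to a field tangent to the level curves, $\eta\circ\Phi_i$ is a constant plus an element of $\mathcal DF$. By the flux condition it comes from a variation $(\delta Z,\delta g)$. Subtracting a translation, we arrange that $\delta Z_1=0$.

Both $\delta H_i$ and the function \eqref{steady} are critical at the centre. So \eqref{dH} gives $\delta\bu_i(0)=b$ and $(1-\Pi)\delta H_i=0$. By \eqref{static}, $(\delta g,\delta Z,b/\ve)$ lies in the kernel of the invertible linearisation of Section \ref{waves}. It therefore vanishes.

(b) We use only the following facts. The wave has two cores of bounded size whose distance tends to infinity. On each of them, after centring, $U_\ve\to W$ and $0\le f_\ve'(\Psi_\ve)\to f'(\Gamma)$ uniformly. For $U_j^\ve$ this was shown in (a). The pairs of \cite{DDMPpair,DDMP} have nonlinearity $s_+^\gamma$, with $\gamma>3$, and their normalised stream functions converge to $\Gamma$ in $C^2$ on the cores \cite[Theorem 2.3]{DDMP}. So the same facts hold for them.

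Suppose that \eqref{stable} fails for some $\phi_\ve$ as $\ve\to0$, and normalise its right side to $1$. Each core of $\phi_\ve$ has zero mass and zero first moment. In particular the interaction energy of the two cores tends to $0$. Passing to weak limits, we find on one of the cores a function $\phi\ne0$ with
\[
\int\frac{\phi^2}{f'(\Gamma)}\le\int\phi\,G\phi,\qquad\int x\phi=0,\qquad\int\phi\,h(W)=0\quad\text{for all }h\in C^1 .
\]

We exclude this by a standard argument; compare \cite{GS}. The function $\phi$ vanishes where $f'(\Gamma)=0$, and $W$ is injective as a function of $r$ on the complementary set. So the radial part of $\phi$ is zero. On the mode $m\ne0$, the operator $G$ has the kernel $\mathsf k_m(r,s)=\frac1{2|m|}\min(r/s,s/r)^{|m|}$, and $\int\mathsf k_1(r,s)|W'(s)|\,s\,ds=|\Gamma'(r)|$. Since $W'=f'(\Gamma)\Gamma'$, the Cauchy--Schwarz inequality gives
\[
\iint\mathsf k_m(r,s)\,|\phi_m(r)||\phi_m(s)|\,rs\,dr\,ds\le\int\frac{|\phi_m|^2}{f'(\Gamma)}\,r\,dr .
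\]
For $\phi_m\ne0$, the mode can have $\int\phi\,G\phi$ equal to $\int\phi^2/f'(\Gamma)$ only if $|m|=1$ and $\phi_m$ is a multiple of $W'$. Thus $\phi=a\cdot\nabla W$. The moment condition gives $a=0$, which is a contradiction.
\end{proof}

\begin{remark}
For three vortices with $\sum m_i=0$, write the sides of the triangle as complex numbers $z_1,z_2,z_3$ with sum zero. Rigid translation is equivalent to $\sum z_i^{-1}=0$, that is, to $z_1^2+z_1z_2+z_2^2=0$. The roots $z_1/z_2$ are simple, so the only infinitesimal deformations are similarities. The impulse is nonzero and fixes the scale and the angle. Equilateral triangles are therefore nondegenerate, and Theorem \ref{main} applies to their desingularizations.
\end{remark}

\begin{thebibliography}{99}

\bibitem{AJY} K. Abe, I.-J. Jeong and Y. Yao, \emph{Stability for multiple Lamb dipoles}, arXiv:2507.16474.

\bibitem{Aref} H. Aref, \emph{Stability of relative equilibria of three vortices}, Phys. Fluids 21 (2009).

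\bibitem{Ar} V. I. Arnold, \emph{Conditions for nonlinear stability of stationary plane curvilinear flows of an ideal fluid}, Dokl. Akad. Nauk SSSR 162 (1965).

\bibitem{CJY} K. Choi, I.-J. Jeong and Y. Yao, \emph{Stability of vortex quadrupoles with odd-odd symmetry}, arXiv:2409.19822.

\bibitem{CL} R. C\^ote and S. Le Coz, \emph{High-speed excited multi-solitons in nonlinear Schr\"odinger equations}, J. Math. Pures Appl. 96 (2011).

\bibitem{CMM} R. C\^ote, Y. Martel and F. Merle, \emph{Construction of multi-soliton solutions for the $L^2$-supercritical gKdV and NLS equations}, Rev. Mat. Iberoam. 27 (2011).

\bibitem{DDMP} J. D\'avila, M. del Pino, M. Musso and S. Parmeshwar, \emph{Global-in-time vortex configurations for the 2D Euler equations}, J. Eur. Math. Soc. (2026), DOI 10.4171/JEMS/1776; arXiv:2310.07238.

\bibitem{DDMPpair} J. D\'avila, M. del Pino, M. Musso and S. Parmeshwar, \emph{Asymptotic properties of vortex-pair solutions for incompressible Euler equations in $\R^2$}, J. Differential Equations 408 (2024).

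\bibitem{DDMPexp} J. D\'avila, M. del Pino, M. Musso and S. Parmeshwar, \emph{An expanding self-similar vortex configuration for the 2D Euler equations}, arXiv:2410.18220.

\bibitem{DDMW} J. D\'avila, M. del Pino, M. Musso and J. Wei, \emph{Gluing methods for vortex dynamics in Euler flows}, Arch. Ration. Mech. Anal. 235 (2020).

\bibitem{DG} M. Dolce and T. Gallay, \emph{The long way of a viscous vortex dipole}, arXiv:2407.13562.

\bibitem{GS} T. Gallay and V. \v Sver\'ak, \emph{Arnold's variational principle and its application to the stability of planar vortices}, Anal. PDE 17 (2024).

\bibitem{KMR} J. Krieger, Y. Martel and P. Rapha\"el, \emph{Two-soliton solutions to the three-dimensional gravitational Hartree equation}, Comm. Pure Appl. Math. 62 (2009).

\bibitem{Mk} R. S. MacKay, \emph{Slow manifolds}, in Energy Localisation and Transfer, World Scientific, 2004.

\bibitem{MB} A. J. Majda and A. L. Bertozzi, \emph{Vorticity and Incompressible Flow}, Cambridge University Press, 2002.

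\bibitem{MP} C. Marchioro and M. Pulvirenti, \emph{Vortices and localization in Euler flows}, Comm. Math. Phys. 154 (1993).

\bibitem{Ma} Y. Martel, \emph{Asymptotic $N$-soliton-like solutions of the subcritical and critical generalized Korteweg--de Vries equations}, Amer. J. Math. 127 (2005).

\bibitem{Me} F. Merle, \emph{Construction of solutions with exactly $k$ blow-up points for the Schr\"odinger equation with critical nonlinearity}, Comm. Math. Phys. 129 (1990).

\bibitem{Min} C. Min, \emph{Symmetric head-on collision of two Lamb dipoles}, arXiv:2611.35162.

\bibitem{Ne} A. I. Neishtadt, \emph{The separation of motions in systems with rapidly rotating phase}, J. Appl. Math. Mech. 48 (1984).

\bibitem{Se} P. Serfati, \emph{Structures holomorphes \`a faible r\'egularit\'e spatiale en m\'ecanique des fluides}, J. Math. Pures Appl. 74 (1995).

\bibitem{SV} D. Smets and J. Van Schaftingen, \emph{Desingularization of vortices for the Euler equation}, Arch. Ration. Mech. Anal. 198 (2010).

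\bibitem{Zb} S. Zbarsky, \emph{From point vortices to vortex patches in self-similar expanding configurations}, Comm. Math. Phys. 388 (2021).

\end{thebibliography}

\end{document}
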